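\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\title[Two flat curves force a constant field]{Magnetic Dirac and Schr\"odinger systems: Two flat dispersion curves force a constant field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

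\begin{abstract}
We study Schr\"odinger and Dirac operators in the plane with a magnetic field that depends on one variable and whose primitive diverges at infinity. Unless the field is constant, we prove that at most one energy dispersion curve of the Schr\"odinger operator is flat, and at most one positive curve of the Dirac operator. Hence the absolute continuity conjectured by Cycon, Froese, Kirsch and Simon holds for every such field up to at most one eigenvalue, and this bound is optimal. The same bound holds for a constant field perturbed by any non-constant bounded electric potential of one variable. The proof continues the field into the complex plane and rescales it where it is large.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A two-dimensional quantum system that is invariant under translations along an edge or an interface is described by its energy dispersion curves. Their slopes are the velocities of the states, and they determine the edge conductance. A flat curve is an infinitely degenerate eigenvalue that carries no current. Barbaroux, Cornean, Le Treust, Raymond and Stockmeyer \cite{BCLRS} showed that the Dirac--Landau operator on a half-plane violates the bulk-edge correspondence under zigzag boundary conditions. For one of the two zigzag conditions, a unit of conductance is lost precisely because a curve becomes flat.

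In this article we determine how many curves can be flat when the field is allowed to vary. In the plane, with a constant field, all of them are. Iwatsuka \cite{Iw} found classes of fields depending on one variable for which none is. Cycon, Froese, Kirsch and Simon \cite[Section 6.5]{CFKS} then conjectured that every non-constant field of one variable gives purely absolutely continuous spectrum. This has been proved under various additional assumptions, mostly on the behavior of the field at infinity \cite{MP,EK,Tu,EKT}. The recent work \cite{Ma} treats compactly supported perturbations of a constant field under sign conditions. To our knowledge, no published result bounds the number of flat curves for a general field, or even rules out that all of them are flat.

Our model is the following. Let $B\in L^1_{\rm loc}(\R)$ and $V\in L^\infty(\R)$ be real, and set
\[
A(t)=\int_0^tB(s)\dd s,\qquad \Phi(t)=\int_0^tA(s)\dd s .
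\]
We assume only that
\begin{equation}\label{eq.conf}
|A(t)|\to\infty\quad\text{as }|t|\to\infty .
\end{equation}
This holds if $B\geq c>0$, as in \cite{Iw}, or if $B$ is periodic with non-zero mean. The field may be rough or unbounded, and it may change sign. With $\mathbf A=(-A(x_2),0)$ and the Pauli matrices $\sigma=(\sigma_1,\sigma_2)$, we consider
\[
\sH=(-i\nabla-\mathbf A)^2+V(x_2),\qquad
\sD=\sigma\cdot(-i\nabla-\mathbf A)+V(x_2)
\]
on $L^2(\R^2)$ and $L^2(\R^2,\C^2)$, respectively. Throughout, ``constant'' means constant almost everywhere.

Our main results are the next two theorems.

\begin{theorem}\label{thm.mag}
Let $V=0$ and let $B$ be a non-constant field satisfying \eqref{eq.conf}.
\begin{enumerate}[\rm (i)]
\item $\sH$ has at most one eigenvalue.
\item The eigenvalues of $\sD$ are contained in $\{-\lambda,0,\lambda\}$ for some $\lambda>0$.
\end{enumerate}
Both operators are absolutely continuous on the orthogonal complement of their eigenfunctions.
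\end{theorem}

\begin{theorem}\label{thm.el}
Let $B=b\neq0$ be constant and let $V\in L^\infty(\R)$ be non-constant. Then each of $\sH$ and $\sD$ has at most one eigenvalue, and is absolutely continuous on the orthogonal complement of its eigenfunctions.
\end{theorem}

\noindent{\bf Comments:}
\begin{enumerate}
\item All four bounds are attained by periodic analytic coefficients. For the magnetic Dirac operator this is due to Novikov and Veselov \cite[Section 4]{NV}. For the Landau Hamiltonian, Danilov \cite{Da} constructed periodic potentials for which a prescribed excited Landau level remains an eigenvalue. The ansatz of \cite{NV} adapts to all four cases (Section~\ref{sec.ex}). In particular, the exceptional eigenvalue in Theorem~\ref{thm.mag}(i) cannot be dispensed with, so that statement is the optimal general form of the conjecture in \cite{CFKS}.

\item The theorems can be read as inverse spectral results. For instance, among all fields satisfying \eqref{eq.conf}, any two eigenvalues of $\sH$ with $V=0$ identify a Landau Hamiltonian. In Theorem~\ref{thm.mag}(ii), the eigenvalue $0$ comes from the Aharonov--Casher modes $(e^{-\xi t-\Phi},0)$ when $A(\pm\infty)=\pm\infty$, and the pair $\pm\lambda$ from the symmetry $\sigma_3\sD\sigma_3=-\sD$.

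\item If both $B$ and $V$ vary, $\sH$ can have two eigenvalues: the examples of \cite{NV} have $V=-B$. We do not know whether three are possible. Nor do we treat doubly periodic coefficients, for which we refer to \cite{Kl,Da}.

\item The proof is guided by a formal computation. In the first example of Section~\ref{sec.ex}, a field with eigenvalue $E$ behaves like $\frac23(t-t_*)^{-2}+\frac49E\log(t-t_*)$ at a complex singularity $t_*$, so the field determines $E$. In general we have no description of the singularities. We replace it by repeated rescaling limits, which isolate the logarithm.
\end{enumerate}

On the half-plane $x_2>0$, let $\sD_\gamma$ act as $\sD$ with the boundary condition $\psi_2=\gamma\psi_1$, or $\psi_1=0$ if $\gamma=+\infty$, as in \cite{BCLRS}. As a by-product we find that the zigzag zero mode is the only flat curve there.

\begin{proposition}\label{prop.half}
Let $A(+\infty)=+\infty$ and $\gamma\in\R\cup\{+\infty\}$. Then $E$ is an eigenvalue of $\sD_\gamma$ if and only if $\gamma=0$ and $V=E$ almost everywhere on $\R_+$.
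\end{proposition}

\subsection{The energy dispersion curves}

\subsubsection{Setting}\label{sec.setting}
We write $t=x_2$. After a Fourier transform in $x_1$, the operators are the direct integrals over $\xi\in\R$ of
\[
\sH_\xi=-\partial_t^2+(\xi+A)^2+V,\qquad
\sD_\xi=\begin{pmatrix}V&d_\xi\\ d_\xi^\dagger&V\end{pmatrix},
\]
where $d_\xi=\xi-\partial_t+A$ and $d_\xi^\dagger=\xi+\partial_t+A$. We take this as their definition. The form domain of $\sH_\xi$ is $\{u\in H^1(\R):Au\in L^2\}$, and $\sD_\xi$ is self-adjoint on its maximal domain. If $u$ is supported in an interval where $|\xi+A|\geq C$, then
\begin{equation}\label{eq.lower}
\|d_\xi u\|\geq C\|u\|,\qquad \|d^\dagger_\xi u\|\geq C\|u\|,
\end{equation}
as one sees by taking the real part of the scalar product with $u$.

By \eqref{eq.conf} and \eqref{eq.lower}, both fibers have compact resolvent. Their eigenvalues are simple, since the Wronskian of two eigenfunctions with the same eigenvalue is constant and integrable. The eigenvalues are therefore real-analytic functions of $\xi$, the dispersion curves. Each of $\sH$ and $\sD$ is unitarily equivalent to the direct sum of the multiplications by its curves, and a non-constant curve contributes only absolutely continuous spectrum \cite[Section XIII.16]{RS}. Thus there is no singular continuous spectrum, and $E$ is an eigenvalue if and only if it is an eigenvalue of every fiber. The same applies to $\sD_\gamma$.

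\subsubsection{Main results for the energy dispersion curves}
Given functions $B,Q,W$ and a primitive $a$ of $2B$, consider the system
\begin{equation}\label{eq.sys}
p'=QP,\qquad P'=(z+a)P-Wp,
\end{equation}
where $z\in\C$ is a parameter and primes denote derivatives in $t$. A \emph{polynomial solution} of degree $n\geq0$ is a solution of the form
\[
p=z^n+\sum_{k=1}^nc_k(t)z^{n-k},\qquad P=\sum_{k=1}^nP_k(t)z^{n-k},
\]
with locally absolutely continuous coefficients. Changing the primitive $a$ only translates $z$. Such solutions correspond to the terminating chains of Laplace transformations studied in \cite{NV}.

\begin{proposition}\label{prop.poly}
Let $A(\pm\infty)=\pm\infty$. If $E$ is an eigenvalue of $\sH$, then \eqref{eq.sys} has a polynomial solution for $Q=1$, $W=E-B-V$. If $E$ is an eigenvalue of $\sD$, it has one for $Q=W=E-V$.
\end{proposition}

We need three families of coefficients, each built from one function $\varphi$. Here $\alpha>0$ and $b\neq0$ are fixed.
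\[
\begin{array}{llll}
\text{(M)}\quad & B=\varphi,\quad & Q=1, & W=E-\alpha\varphi;\\
\text{(S)} & B=b, & Q=1, & W=E-\varphi;\\
\text{(D)} & B=b, & Q=E-\varphi,\quad & W=E-\varphi.
\end{array}
\]
The heart of the article is the following local statement.

\begin{theorem}\label{thm.rigid}
Let $\varphi$ be locally integrable on an interval. If, in one of the cases {\rm (M)}, {\rm (S)}, {\rm (D)}, the system \eqref{eq.sys} has polynomial solutions for two different values of $E$, then $\varphi$ is constant.
\end{theorem}

{\it Organization of this article.} Section~\ref{sec.spec} deduces Theorems~\ref{thm.mag} and~\ref{thm.el} from Proposition~\ref{prop.poly} and Theorem~\ref{thm.rigid}, and gives the examples. Propositions~\ref{prop.poly} and~\ref{prop.half} are proved in Section~\ref{sec.flat}. In Section~\ref{sec.series} we show that a counterexample to Theorem~\ref{thm.rigid} produces a solution of a scale-invariant problem. In Section~\ref{sec.proof} we show that this problem has no solution. The rescaling lemma used in both steps is proved in the appendix.

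\section{Counting flat curves}\label{sec.spec}

\begin{proof}[Proof of Theorems~\ref{thm.mag} and~\ref{thm.el}]
By Section~\ref{sec.setting} it is enough to count flat curves. If $A$ has the same sign at both ends, then $\inf_t|\xi+A(t)|\to\infty$ as $\xi$ tends to one of $\pm\infty$. All curves are then unbounded, by the form of $\sH_\xi$ and by \eqref{eq.lower}. The change $(A,\xi)\to(-A,-\xi)$ preserves $\sH_\xi$ and turns $\sD_\xi$ into $\sigma_2\sD_\xi\sigma_2$. So we may assume $A(\pm\infty)=\pm\infty$.

By Proposition~\ref{prop.poly}, every eigenvalue gives a polynomial solution. For $\sH$ with $V=0$ we are in case (M), with $\alpha=1$ and $\varphi=B$. For $\sH$ with $B=b$ we are in case (S), with $\varphi=b+V$. For $\sD$ with $B=b$ we are in case (D), with $\varphi=V$. Theorem~\ref{thm.rigid} settles these three cases.

Finally let $V=0$ and let $\lambda>0$ be an eigenvalue of $\sD$. We have a polynomial solution of some degree $n$ with $Q=W=\lambda$. The coefficient of $z^n$ in the second equation of \eqref{eq.sys} shows that $n\geq1$ and $P_1=\lambda$. Differentiating that equation gives
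\[
P''=(z+a)P'-(\lambda^2-2B)P .
\]
Thus $(P/\lambda,P'/\lambda)$ is a polynomial solution in case (M), with $\alpha=2$, $\varphi=B$ and $E=\lambda^2$. By Theorem~\ref{thm.rigid} there is at most one such $\lambda$. The spectrum of $\sD$ is symmetric, so the proof is complete.
\end{proof}

\subsection{Sharpness}\label{sec.ex}
For $C_1,C_2>0$, every solution of $v''=C_1-C_2e^v$ is periodic, because the potential $C_2e^v-C_1v$ is strictly convex and confining. Let $a=2A$. If $v''=2B-e^v$, then
\[
(p,P)=(z+a-v',\,e^v)
\]
solves \eqref{eq.sys} with $Q=1$ and $W=e^v$. If moreover $e^v=E-B-V$, then $u=p(t,2\xi)e^{-\xi t-\Phi}$ solves $\sH_\xi u=Eu$. For $E,b>0$ and non-constant $v$, we obtain the following examples.
\begin{enumerate}
\item Let $v''=2E-3e^v$, $B=E-e^v$ and $V=0$. Then $E$ is an eigenvalue of $\sH$.
\item Let $v''=E-2e^v$ and $B=(E-e^v)/2$. The computation above with $V=B$ gives $d^\dagger_\xi d_\xi u=Eu$. Hence $(E^{-1/2}d_\xi u,u)$ is an eigenfunction of $\sD_\xi$, with no potential, for the eigenvalue $\sqrt E$.
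\item Let $v''=2b-e^v$, $B=b$ and $V=-e^v$. Then $b$ is an eigenvalue of $\sH$.
\item Let $v''=2b-e^{2v}$, $B=b$ and $V=-e^v$. The same pair $(p,P)$ now solves \eqref{eq.sys} with $Q=W=e^v$, and $(p,P)e^{-\xi t-\Phi}$ with $z=2\xi$ lies in $\ker\sD_\xi$.
\end{enumerate}
The mean of $B$ is $E/3$, $E/4$, $b$ and $b$, respectively. So $\Phi$ grows quadratically and all these functions have Gaussian decay. For small oscillations of $v$ the field is strictly positive.

\section{Flat dispersion curves}\label{sec.flat}

We make the momentum complex, following Thomas \cite{Th}, and conclude with Liouville's theorem, as in proofs of the Borg--Marchenko theorem \cite{Be}.

Fix $E\in\R$ and assume $A(+\infty)=+\infty$. For $\xi\in\C$, a solution of $\sH_\xi u=Eu$ is called \emph{decaying} if $u,u',Au$ are square integrable near $+\infty$. A solution of $\sD_\xi u=Eu$ is called decaying if $u$ is square integrable near $+\infty$.

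Put $y=u$ in the Dirac case. In the Schr\"odinger case, for $\xi\neq0$, put
\[
y=\frac1{2\xi}(\xi u-u',\,\xi u+u').
\]
In both cases
\begin{equation}\label{eq.y}
y'=-(\xi+A)\sigma_3y+My+\xi^{-1}Ky,
\end{equation}
where $M$ and $K$ are locally integrable matrices independent of $\xi$, and $M$ is off-diagonal. For $\sD_\xi$ we have $M_{12}=-M_{21}=E-V$ and $K=0$. For $\sH_\xi$ we have $M_{21}=-M_{12}=A$ and $Ky=\frac12(A^2+V-E)(y_1+y_2)(-1,1)$.

\begin{lemma}\label{lem.line}
For every $\xi\in\C$ the decaying solutions form a line. Locally in $\xi$, this line has a generator with holomorphic Cauchy data. Moreover, there is $T$ such that $|y_2|\leq|y_1|$ on $[T,\infty)$ for every decaying solution with $\Re\xi\geq0$, $\xi\neq0$.
\end{lemma}

\begin{proof}
Let $\xi$ vary in a bounded open set and let $T_0$ be large.

In the Schr\"odinger case, $\Re((\xi+A)^2+V-E)\geq A^2/2\geq1$ on $(T_0,\infty)$. By the Lax--Milgram theorem there is exactly one decaying solution with a given value $u(T_0)$, and it is holomorphic in $\xi$. For a decaying solution,
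\[
-\bar uu'(t)=\int_t^\infty\Big(|u'|^2+\big((\xi+A)^2+V-E\big)|u|^2\Big)\dd s .
\]
Multiplying by $\bar\xi$ and taking real parts gives
\begin{align*}
|\xi|^2\big(|y_1|^2-|y_2|^2\big)(t)
={}&\Re\xi\int_t^\infty\big(|u'|^2+(A^2+V-E)|u|^2\big)\dd s\\
&+|\xi|^2\int_t^\infty(\Re\xi+2A)|u|^2\dd s .
\end{align*}
This is non-negative for $\Re\xi\geq0$ and $t\geq T$, if $A\geq0$ and $A^2+V-E\geq0$ on $[T,\infty)$.

In the Dirac case put $w=E-V$. The decaying solutions are the $L^2(T_0,\infty)$ solutions of
\begin{align*}
u_1(t)&=e^{-\int_{T_0}^t(\xi+A)}u_1(T_0)+\int_{T_0}^te^{-\int_s^t(\xi+A)}w(s)u_2(s)\dd s,\\
u_2(t)&=\int_t^\infty e^{-\int_t^s(\xi+A)}w(s)u_1(s)\dd s .
\end{align*}
The integral operator is a contraction if $\Re\xi+A\geq\|w\|_\infty+1$ on $(T_0,\infty)$. This gives the first two claims. Next,
\[
(|u_1|^2-|u_2|^2)'=-2(\Re\xi+A)|u|^2+4w\Re(u_1\bar u_2)\leq0
\]
wherever $A\geq\|w\|_\infty$, provided $\Re\xi\geq0$. An integrable non-increasing function on a half-line $[T,\infty)$ is non-negative, which proves the last claim.
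\end{proof}

\begin{lemma}\label{lem.asym}
Let $y$ come from a non-zero decaying solution. As $|\xi|\to\infty$ with $\Re\xi\geq0$, we eventually have $y_1(0)\neq0$, and for every $t$
\begin{equation}\label{eq.asym}
e^{\xi t+\Phi(t)}\,\frac{y(t)}{y_1(0)}\longrightarrow(1,0).
\end{equation}
\end{lemma}

\begin{proof}
Fix $L>\max(T,0)$ and normalize $y_1(L)=1$, so that $|y_2(L)|\leq1$. On $[-L,L]$ put $Y(t)=e^{\xi(t-L)+\Phi(t)-\Phi(L)}y(t)$ and $\omega(t,s)=e^{-2\int_t^s(\xi+A)}$. By \eqref{eq.y},
\begin{align*}
Y_1(t)&=1-\int_t^L\big(M_{12}Y_2+\xi^{-1}(KY)_1\big)\dd s,\\
Y_2(t)&=\omega(t,L)y_2(L)-\int_t^L\omega(t,s)\big(M_{21}Y_1+\xi^{-1}(KY)_2\big)\dd s .
\end{align*}
The kernel $\omega$ is bounded for $-L\leq t\leq s\leq L$, uniformly in $\Re\xi\geq0$. By Gronwall's lemma, $Y$ is uniformly bounded for $|\xi|\geq1$. The first equation then shows that the functions $Y_1$ form a precompact family in $C([-L,L])$.

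The Riemann--Lebesgue lemma holds uniformly in the closed half-plane and on precompact subsets of $L^1$. It gives $Y_2(t)=\omega(t,L)y_2(L)+o(1)$, uniformly in $t$. Inserting this in the first equation and applying the same lemma, we get $Y_1\to1$.

The left side of \eqref{eq.asym} equals $Y(t)/Y_1(0)$ and does not depend on $L$. Its distance to $(1,0)$ has upper limit at most $e^{2\Phi(t)-2\Phi(L)}$. It remains to let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.poly}]
Apply both lemmas after replacing $(t,\xi,A(t))$ by $(-t,-\xi,-A(-t))$, and $u_2$ by $-u_2$ in the Dirac case. We find that the solutions decaying at $-\infty$ also form a holomorphic line, and that they satisfy \eqref{eq.asym} in the half-plane $\Re\xi\leq0$. Since $E$ is an eigenvalue of every fiber, the two lines coincide for real $\xi$, hence for all $\xi\in\C$. Therefore \eqref{eq.asym} holds as $|\xi|\to\infty$ in $\C$.

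Consider the ratio $u'(0)/u(0)$ on this line, or $u_2(0)/u_1(0)$ in the Dirac case. It is meromorphic on $\C$, and it is $O(|\xi|)$ at infinity by \eqref{eq.asym}. So it is a rational function $f_2/f_1$, where we choose $f_1$ with leading term $(2\xi)^n$.

The solution $u$ with Cauchy data $(f_1(\xi),f_2(\xi))$ at $0$ is entire in $\xi$. It is decaying when $f_1(\xi)\neq0$, and $y_1(0)=(2\xi)^n(1+o(1))$. In the Schr\"odinger case put $p=e^{\xi t+\Phi}u$ and $P=p'$. In the Dirac case put $(p,P)=e^{\xi t+\Phi}u$.

By \eqref{eq.asym} and Liouville's theorem, $p$ is a monic polynomial of degree $n$ in $z=2\xi$, and $P$ is a polynomial of lower degree. Their coefficients are linear combinations of their values at $n+1$ fixed points $z$, so they are locally absolutely continuous. The eigenvalue equation becomes \eqref{eq.sys} with $a=2A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.half}]
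If $\gamma=0$ and $V=E$, then $(e^{-\xi t-\Phi},0)$ is an eigenfunction of every fiber. Conversely, let $E$ be an eigenvalue. The decaying solutions satisfy the boundary condition for real $\xi$, hence for all $\xi$. By \eqref{eq.asym} at $t=0$, we have $\gamma=0$.

Let $u(0)=(1,0)$. For $t\geq0$, the function $(p,P)=e^{\xi t+\Phi}u$ is entire in $\xi$. It tends to $(1,0)$ at infinity in $\Re\xi\geq0$, by Lemma~\ref{lem.asym}. It is bounded in $\Re\xi\leq0$, by Gronwall's lemma applied to \eqref{eq.sys}. Hence $(p,P)\equiv(1,0)$, and \eqref{eq.sys} gives $W=E-V=0$.
\end{proof}

\section{The auxiliary formal series}\label{sec.series}

To treat the three cases together, we regard $b$ and $E$ as free parameters and write
\[
B=b+\beta\varphi,\qquad W=E-\alpha\varphi .
\]
In case (M), $\beta=1$, and Theorem~\ref{thm.rigid} concerns $b=0$. In cases (S) and (D), $\beta=0$ and $\alpha=1$. We set $\ell=2$ in cases (M) and (S), and $\ell=1$ in case (D).

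\subsection{Continuation and rescaling}
A polynomial solution of degree $0$ forces $W=0$, so that $\varphi$ is constant. For degree $n\geq1$, the system \eqref{eq.sys} reads
\begin{equation}\label{eq.coef}
P_1=W,\qquad c_k'=QP_k,\qquad P_k'=P_{k+1}+aP_k-Wc_k\quad(1\leq k\leq n),
\end{equation}
with $P_{n+1}=0$. Substituting $\varphi=(E-P_1)/\alpha$ here and in $a'=2B$, we obtain an autonomous polynomial system for $(a,c_k,P_k)$. In particular, $\varphi$ is real-analytic.

From now on $t$ is complex and $\varphi$ is holomorphic on a disc. For given $\varphi$ the differential equations in \eqref{eq.coef} are linear. So a polynomial solution extends to any larger disc to which $\varphi$ extends.

\begin{lemma}\label{lem.zoom}
Let $\varphi$ be holomorphic and non-constant near $t_0$, and suppose that \eqref{eq.sys} has a polynomial solution for some $b,E$. Let $\Omega$ be the largest disc centered at $t_0$, possibly $\C$, to which $\varphi$ extends holomorphically. Then there are $t_j\in\Omega$ and positive $\delta_j\to0$ such that the functions
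\begin{equation}\label{eq.resc}
\varphi_j(s)=\delta_j^\ell\,\varphi(t_j+\delta_js)
\end{equation}
are defined on the unit disc and converge there, locally uniformly, to some $\varphi_\infty\not\equiv0$.
\end{lemma}

The proof is given in the appendix. The degree of the polynomial solution may drop in this limit, and its coefficients may diverge. We therefore encode its existence by a condition on $\varphi$ alone.

\subsection{The series $\fm$ and $\fn$}
Let $f$ be a formal series $\sum_{k\geq1}f_kz^{-k}$ plus a polynomial in $z$. The \emph{rank} of $f$ is the rank of the Hankel matrix $(f_{i+j-1})_{i,j\geq1}$. By Kronecker's theorem \cite[Chapter XV, \S10]{Ga}, the rank is $r<\infty$ if and only if $f$ is the expansion at infinity of a rational function with exactly $r$ poles in $\C$, counted with multiplicity. In that case the leading $r\times r$ block is invertible, and the coefficients of the monic denominator solve a linear system with this block as matrix.

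Rank is subadditive for sums and products, and invariant under affine changes of $z$. The condition ``rank $\leq N$'' is the vanishing of minors. Hence it survives coefficientwise limits, and analytic continuation in a parameter.

Define $\fm_\varphi^{b,E}(t,z)=\sum_{k\geq1}m_k(t)z^{-k}$ by
\[
m_1=W,\qquad m_{k+1}=m_k'-2(k-1)Bm_{k-1}+Q\sum_{i+j=k}m_im_j .
\]
Each $m_k$ is a fixed polynomial in $b$, $E$, $\varphi$ and the derivatives of $\varphi$. The recursion is equivalent to $\partial_t\fm+2B\partial_z\fm+Q\fm^2=z\fm-W$. Thus, for any primitive $a$ of $2B$, the series $\mu(t,z)=\fm_\varphi^{b,E}(t,z+a(t))$ is the unique formal solution of order $O(z^{-1})$ of
\begin{equation}\label{eq.ric}
\mu'+Q\mu^2=(z+a)\mu-W .
\end{equation}
If $(p,P)$ is a polynomial solution of degree $n$, then $P/p$ solves \eqref{eq.ric}. So $\fm_\varphi^{b,E}(t,\cdot)$ has rank at most $n$ for every $t$. Under the rescaling \eqref{eq.resc}, the recursion gives
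\begin{equation}\label{eq.hom}
\fm_{\varphi_j}^{\delta_j^2b,\,\delta_j^\ell E}(s,z)=\delta_j^{\ell-1}\,\fm_\varphi^{b,E}(t_j+\delta_js,\,z/\delta_j).
\end{equation}

Let $(\dot b,\dot E)=(0,1)$ in cases (M) and (D), and $(\dot b,\dot E)=(1,-1)$ in case (S). We set
\[
\fm_\varphi=\fm_\varphi^{0,0},\qquad
\fn_\varphi=\frac{\mathrm d}{\mathrm d\varepsilon}\Big|_{\varepsilon=0}\fm_\varphi^{\varepsilon\dot b,\,\varepsilon\dot E}.
\]
By \eqref{eq.hom}, $\fn_{\varphi_j}(s,z)=\delta_j^{-1}\fn_\varphi(t_j+\delta_js,z/\delta_j)$.

Take $b=E=0$, and let $a$ and $\dot a$ be primitives of $2\beta\varphi$ and $2\dot b$. Linearizing \eqref{eq.ric} shows that
\begin{equation}\label{eq.nudef}
\nu(t,z)=\fn_\varphi(t,z+a)+\dot a\,\partial_z\fm_\varphi(t,z+a)
\end{equation}
satisfies
\begin{equation}\label{eq.nu}
\nu'+(2Q\mu-z-a)\nu=\dot a\mu-\dot E-\chi\mu^2,
\end{equation}
where $\chi=1$ in case (D) and $\chi=0$ otherwise. An equation of this form determines the coefficients of a formal solution recursively, starting from the highest power of $z$. In particular, its solution is unique.

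\begin{definition}
A \emph{profile of order $N$} is a holomorphic function $\varphi\not\equiv0$ on a disc such that $\fm_\varphi(t,\cdot)$ and $\fn_\varphi(t,\cdot)$ have rank at most $N$ for every $t$.
\end{definition}

Profiles of order $N$ are stable under restriction, analytic continuation, rescaling and non-zero locally uniform limits.

\subsection{From two energies to a profile}

\begin{proposition}\label{prop.limit}
If a non-constant $\varphi$ satisfies the hypothesis of Theorem~\ref{thm.rigid}, then there exists a profile of some finite order.
\end{proposition}

\begin{proof}
Let $E_1,E_2$ be the two energies, let $n_1,n_2$ be the degrees, and put $\Delta=E_1-E_2$. Take $\varphi_j\to\varphi_\infty$ from Lemma~\ref{lem.zoom}. By \eqref{eq.hom}, the series
\[
\fm_{j,i}=\fm_{\varphi_j}^{\delta_j^2b,\,\delta_j^\ell E_i}\qquad(i=1,2)
\]
have rank at most $n_i$ at every point. They converge coefficientwise to $\fm_{\varphi_\infty}$, which therefore has rank at most $n_1$.

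In cases (M) and (D), the quotient $(\fm_{j,1}-\fm_{j,2})/(\delta_j^\ell\Delta)$ has rank at most $n_1+n_2$. It converges coefficientwise to $\fn_{\varphi_\infty}$, and we are done.

In case (S) this quotient is not enough, and we compare the two energies at different momenta. Fix $s_0$ in the unit disc. Put $\varepsilon=\delta_j^2$, $a=2\varepsilon b(s-s_0)$, and
\[
z_1=\zeta+\frac{\varepsilon\Delta}{\zeta},\qquad z_2=\zeta-\frac{\varepsilon\Delta}{\zeta},
\]
so that $z_1^2/4-\varepsilon E_1=z_2^2/4-\varepsilon E_2$. Consider the following series in $\zeta^{-1}$:
\[
\mu_i=\fm_{j,i}(s,z_i+a),\qquad g_i=\mu_i-\tfrac12(z_i+a).
\]
Equation \eqref{eq.ric} becomes
\[
g_i'+g_i^2=\tfrac14(z_i+a)^2-\varepsilon b-\varepsilon E_i+\varphi_j .
\]
The two right sides differ by $\frac12(z_1-z_2)a=2\varepsilon^2b\Delta(s-s_0)/\zeta$. Since $b\neq0$, we may define $X_j=\zeta(g_1-g_2)/(2\varepsilon^2b\Delta)$, and we find
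\[
X_j'+(\mu_1+\mu_2-\zeta-a)X_j=s-s_0 .
\]
This equation gives each coefficient of $X_j$ as a polynomial in $s-s_0$, $a$, the coefficients of $\mu_1+\mu_2$, and their derivatives. Hence $X_j$ converges coefficientwise to the solution $X$ of
\[
X'+(2\fm_{\varphi_\infty}-\zeta)X=s-s_0 .
\]
As a rational function of $\zeta$, $\mu_i$ has at most $2n_i$ poles. So $X_j$, and therefore $X$, has rank at most $2(n_1+n_2)$.

Finally, substitution shows that $\nu=s-s_0+\zeta X$ solves \eqref{eq.nu} with $z=\zeta$, $a=0$, $\dot a=2(s-s_0)$ and $\dot E=-1$. By uniqueness and \eqref{eq.nudef}, $\fn_{\varphi_\infty}(s_0,\zeta)=\zeta X(s_0,\zeta)$. This has rank at most $2(n_1+n_2)$, and $s_0$ was arbitrary.
\end{proof}

\section{Proof of the rigidity theorem}\label{sec.proof}

By Proposition~\ref{prop.limit}, Theorem~\ref{thm.rigid} follows from the next statement.

\begin{proposition}\label{prop.none}
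In each of the cases {\rm (M)}, {\rm (S)}, {\rm (D)}, there is no profile of finite order.
\end{proposition}

Throughout this section we assume that profiles of order $N$ exist, and we take $b=E=0$.

\subsection{Minimal profiles}
Let $r$ be the least value of $\max_t\operatorname{rank}\fm_\varphi(t,\cdot)$ among the profiles of order $N$. Since $m_1=-\alpha\varphi\not\equiv0$, we have $r\geq1$. We call a profile \emph{minimal} if it attains this value. A point of a minimal profile is \emph{regular} if the rank there equals $r$, that is, if the leading $r\times r$ Hankel minor does not vanish.

Near a regular point we have $\fm_\varphi=\hat P/\hat p$. Here $\hat p=z^r+\hat c_1z^{r-1}+\cdots$ and $\hat P$ are coprime polynomials with holomorphic coefficients. Let
\[
\tau(t)=\prod_{\hat p(t,z_i)=0}\hat P(t,z_i)\neq0
\]
be their resultant. Given a primitive $a$ of $2\beta\varphi$, put $p(t,z)=\hat p(t,z+a)$ and $P(t,z)=\hat P(t,z+a)$. Then $c_1=\hat c_1+ra$.

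\begin{lemma}\label{lem.min}
Let $t_0$ be a regular point of a minimal profile $\varphi$. Then $(p,P)$ is a polynomial solution of \eqref{eq.sys}, and $\varphi$ is not constant. Every point of the disc $\Omega$ of Lemma~\ref{lem.zoom} is regular, and $\tau'/\tau=-\hat c_1$ on $\Omega$.
\end{lemma}

\begin{proof}
Inserting $\mu=P/p$ in \eqref{eq.ric} gives
\[
P(QP-p')+p\big(P'-(z+a)P+Wp\big)=0 .
\]
Thus $p$ divides $QP-p'$, which has degree less than $r$ and so vanishes. This proves \eqref{eq.sys}. In particular $c_1'=QW$, and
\begin{equation}\label{eq.c1}
\hat c_1'=-(\alpha+2r\beta)\varphi\quad\text{in (M) and (S)},\qquad
\hat c_1'=\varphi^2\quad\text{in (D)}.
\end{equation}
If $\varphi$ were constant, then $\fm_\varphi$ and $\hat c_1$ would not depend on $t$. By \eqref{eq.c1} we would have $\varphi=0$, which is excluded.

The solution $(p,P)$ extends to $\Omega$, and so does its resultant $\tau$. Suppose first that the roots $z_i$ of $p$ are simple and that $\tau\neq0$. Then $z_i'=-QP(z_i)/\partial_zp(z_i)$, and \eqref{eq.sys} gives
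\[
\frac{\tau'}{\tau}=\sum_i(z_i+a)-Q\sum_i\frac{\partial_zP(z_i)}{\partial_zp(z_i)}=ra-c_1 .
\]
The last sum vanishes because it is the sum of the residues of $\partial_zP/p=O(z^{-2})$. When $\tau'$ is computed from \eqref{eq.coef}, the relation $\tau'=(ra-c_1)\tau$ is a polynomial identity in $a,Q,c_k,P_k$. Hence it holds without the two assumptions. Since $\tau(t_0)\neq0$, it follows that $\tau$ has no zeros on $\Omega$, and the rank is $r$ everywhere.
\end{proof}

We always consider a minimal profile on such a disc $\Omega$. We fix a holomorphic logarithm of $\tau$ on $\Omega$, and choose the primitive
\begin{equation}\label{eq.gauge}
a=\theta\,\frac{\tau'}{\tau},\qquad\theta=\frac{2\beta}{\alpha+2r\beta}.
\end{equation}
It satisfies $a'=2\beta\varphi$, by \eqref{eq.c1} in case (M) and trivially in the other two cases. With this choice,
\begin{equation}\label{eq.c1tau}
c_1=-\frac{\alpha}{\alpha+2r\beta}\,\frac{\tau'}{\tau}.
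\end{equation}

A \emph{local quantity of weight $w$} is a rational function $F[\varphi](t)$ of finitely many of $\varphi(t),\varphi'(t),\dots$ with two properties. Its denominator does not vanish at regular points of minimal profiles, and $F[\varphi_j](s)=\delta_j^wF[\varphi](t_j+\delta_js)$ under every rescaling \eqref{eq.resc}.

By Kronecker's theorem and \eqref{eq.hom}, the coefficients of $\hat p$, $\hat P$ and $\fn_\varphi$ are local quantities. If $z$ is given weight $1$, these three expressions have total weights $r$, $r+\ell-1$ and $-1$. Hence $a$ is local of weight $1$, and $\tau$ is local of weight $r(r+\ell-1)>0$.

\begin{lemma}\label{lem.recur}
For every minimal profile $\varphi$ there are $t_j\in\Omega$, $\delta_j\to0$, and a minimal profile $\varphi_\infty$ that is regular at $0$, such that
\[
\delta_j^w\,F[\varphi](t_j+\delta_js)\longrightarrow F[\varphi_\infty](s)
\]
uniformly near $s=0$, for every local quantity $F$ of weight $w$.
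\end{lemma}

\begin{proof}
Lemma~\ref{lem.zoom} applies, by Lemma~\ref{lem.min}. The limit $\varphi_\infty$ is a profile of order $N$, and $\fm_{\varphi_\infty}$ has rank at most $r$. By the definition of $r$, it is minimal. Replacing $t_j$ by $t_j+\delta_js_0$ for a suitable $s_0$, we may assume that $0$ is a regular point. The derivatives of $\varphi_j$ converge near $0$, and the denominator of $F[\varphi_\infty]$ does not vanish there.
\end{proof}

\subsection{Removing the poles of $\nu p^2$}
Let $\nu$ be given by \eqref{eq.nudef} and put $R=\nu p^2$. Then
\begin{equation}\label{eq.Rdef}
R(t,z)=\Big(\fn_\varphi\,\hat p^2+\dot a\,(\hat p\,\partial_z\hat P-\hat P\,\partial_z\hat p)\Big)(t,z+a).
\end{equation}
So $R$ has rank at most $N$, and $R=O(z^{2r-1})$. Since $p'/p=Q\mu$, equation \eqref{eq.nu} becomes
\begin{equation}\label{eq.R}
R'-(z+a)R=\dot a\,pP-\dot E\,p^2-\chi P^2 .
\end{equation}

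\begin{lemma}\label{lem.poly}
There is a minimal profile for which $R$ is a polynomial in $z$ at every point.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the coefficient of $z^{-1}$ in $R$. This coefficient is unchanged by translations of $z$. By \eqref{eq.Rdef} it is also the coefficient of $z^{-1}$ in $\fn_\varphi\hat p^2$, so it is a local quantity of weight $2r$. Put
\[
\rho=\Gamma\,\tau^{-\theta}.
\]
By \eqref{eq.gauge} and \eqref{eq.R}, $(\tau^{-\theta}R)'-z\tau^{-\theta}R$ is a polynomial in $z$. Consequently
\begin{equation}\label{eq.tail}
\tau^{-\theta}R=\text{polynomial}+\sum_{k\geq0}\rho^{(k)}(t)\,z^{-k-1}.
\end{equation}
Since the rank is at most $N$, the determinant $\det(\rho^{(i+j)})_{0\leq i,j\leq N}$ vanishes identically. It is the Wronskian of the holomorphic functions $\rho,\rho',\dots,\rho^{(N)}$, which are therefore linearly dependent over $\C$. So $\Pi(\partial_t)\rho=0$ for some monic polynomial $\Pi$ with constant coefficients.

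Let $k_0$ be the least degree of such a $\Pi$ among all minimal profiles. In view of \eqref{eq.tail}, it suffices to show that $k_0=0$.

The function $\rho$ scales with the exponent $\kappa=2r-\theta r(r+\ell-1)$. In cases (S) and (D) we have $\kappa=2r$, and in case (M)
\[
\kappa=\frac{2r(\alpha+r-1)}{\alpha+2r}.
\]
Thus $\kappa>0$ in every case. As $\theta$ is real, a change of logarithm multiplies $\rho$ by a constant of modulus one. Lemma~\ref{lem.recur} therefore gives
\begin{equation}\label{eq.rholim}
\omega_j\,\delta_j^\kappa\,\rho(t_j+\delta_js)\longrightarrow\rho[\varphi_\infty](s),\qquad|\omega_j|=1,
\end{equation}
uniformly near $0$, and hence with all derivatives.

Start from a minimal profile that attains $k_0$. The left side of \eqref{eq.rholim} is annihilated by $\delta_j^{k_0}\Pi(\delta_j^{-1}\partial_s)$, and the coefficients of this operator converge to those of $\partial_s^{k_0}$. We obtain a minimal profile with $\rho^{(k_0)}=0$.

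Suppose $k_0\geq1$. For this new profile, $\rho^{(k_0-1)}$ is a constant $C$. Apply \eqref{eq.rholim} to it. The derivative of order $k_0-1$ of the left side is $\omega_j\delta_j^{\kappa+k_0-1}C$, which tends to $0$. The limit is then a minimal profile with $\rho^{(k_0-1)}=0$, contrary to the definition of $k_0$.
\end{proof}

\subsection{The logarithmic obstruction}

\begin{proof}[Proof of Proposition~\ref{prop.none}]
Take the profile given by Lemma~\ref{lem.poly}. Since $p$ and $P$ are coprime and $\deg R\leq2r-1$, there are unique polynomials
\[
q=\sum_{k=1}^rq_kz^{r-k},\qquad\tilde q=\sum_{k=1}^r\tilde q_kz^{r-k}
\]
such that $R=p\tilde q-Pq$. They are obtained from the polynomial part of $R$ by inverting the Sylvester matrix, whose determinant is $\pm\tau$. If $r=1$ we put $q_2=\tilde q_2=0$.

Inserting $R=p\tilde q-Pq$ in \eqref{eq.R} and using \eqref{eq.sys}, we get
\[
P\big(Q\tilde q+\chi P-q'\big)+p\big(\tilde q'-(z+a)\tilde q+Wq-\dot aP+\dot Ep\big)=0 .
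\]
The first bracket is divisible by $p$ and has degree less than $r$. So both brackets vanish:
\begin{equation}\label{eq.q}
q'=Q\tilde q+\chi P,\qquad\tilde q'=(z+a)\tilde q-Wq+\dot aP-\dot Ep .
\end{equation}
The coefficient of $z^r$ in the second equation gives $\tilde q_1=\dot E$. In what follows, $t_j$, $\delta_j$ and $\varphi_\infty$ are given by Lemma~\ref{lem.recur}.

\smallskip
\emph{Cases {\rm (M)} and {\rm (S)}.} Here $q'=\tilde q$, so $q_1'=\dot E$. The coefficient of $z^{r-1}$ in the second equation of \eqref{eq.q} gives
\[
q_2'=Wq_1+\dot Ec_1-\dot Ea-\dot aW .
\]
Set $G=c_1q_1-q_2-\dot a\,c_1$. Using $c_1'=W$, \eqref{eq.gauge} and \eqref{eq.c1tau}, we obtain
\begin{equation}\label{eq.G}
G'=\dot Ea-2\dot bc_1=\frac{2(\beta\dot E+\alpha\dot b)}{\alpha+2r\beta}\,\frac{\tau'}{\tau}=\frac{2}{\alpha+2r\beta}\,\frac{\tau'}{\tau}.
\end{equation}

We claim that $G$ is a local quantity of weight $0$. Adding a constant $C$ to $\dot a$ adds $C\partial_zp$ to $q$, by \eqref{eq.Rdef}. This adds $Cr$ to $q_1$ and $C(r-1)c_1$ to $q_2$, so $G$ is unchanged. We may thus compute $G(t)$ with $\dot a(t)=0$. Then $R$ has total weight $2r-1$ and $P$ has total weight $r+1$, so $q$ has total weight $r-2$. Hence $q_1$ and $q_2$ are local of weights $-1$ and $0$. Since $c_1$ has weight $1$, the claim follows.

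By Lemma~\ref{lem.recur}, $G(t_j)$ is bounded, whereas
\[
|\tau(t_j)|\sim\delta_j^{-r(r+1)}\,|\tau[\varphi_\infty](0)|\longrightarrow\infty .
\]
But \eqref{eq.G} says that $G-\frac{2}{\alpha+2r\beta}\log\tau$ is constant on $\Omega$. This is a contradiction.

\smallskip
\emph{Case {\rm (D)}.} Here $a=0$, and we take $\dot a=0$. The first equation of \eqref{eq.q} gives $q_1'=Q\tilde q_1+P_1=2W$. Now $P$ has total weight $r$, so $q$ has total weight $r-1$, and $q_1$ is a local quantity of weight $0$.

The functions $F_\pm(t)=p(t,0)\pm iP(t,0)$ are local of weight $r$. By \eqref{eq.sys} at $z=0$, they satisfy $F_\pm'=\mp iWF_\pm$. Hence
\[
F_\pm=C_\pm e^{\mp iq_1/2}\quad\text{on }\Omega
\]
for some constants $C_\pm$. By Lemma~\ref{lem.recur}, $q_1(t_j)$ is bounded, and so are $F_\pm(t_j)$. Therefore $F_\pm[\varphi_\infty](0)=\lim\delta_j^rF_\pm(t_j)=0$. This means that the polynomials $\hat p$ and $\hat P$ of $\varphi_\infty$ at $s=0$ have the common root $z=0$. They are coprime, so this is again a contradiction.
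\end{proof}

Logarithmic terms at movable singularities are the classical obstruction in the Painlev\'e test \cite{ARS}. The identity \eqref{eq.G} plays that role here without any expansion of $\varphi$.

\appendix
\section{Lemma on rescaling limits}

The second step below is the usual point selection argument, as in \cite{Za,PQS}.

\begin{proof}[Proof of Lemma~\ref{lem.zoom}]
Let $d(t)\in(0,\infty]$ be the distance from $t$ to $\partial\Omega$. The polynomial solution has degree $n\geq1$ and is holomorphic on $\Omega$.

\smallskip
\emph{Step 1.} We show that there are $\eta>0$ and $x_j\in\Omega$ with
\begin{equation}\label{eq.big}
|\varphi(x_j)|\to\infty,\qquad d(x_j)^\ell|\varphi(x_j)|\geq\eta .
\end{equation}
If $\Omega=\C$, this follows from Liouville's theorem. Suppose that $\Omega$ is bounded and that \eqref{eq.big} fails. Then, for every $\eta>0$,
\[
|\varphi|\leq C_\eta+\eta\,d^{-\ell}\quad\text{on }\Omega .
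\]
Let $|c|$ and $|P|$ be the Euclidean norms of $(c_k)$ and $(P_k)$, and let $\partial$ be the outward derivative along a radius, so that $\partial d=-1$. All bounds below are uniform in the radius. By \eqref{eq.coef},
\begin{equation}\label{eq.rad}
\partial|c|\leq|Q||P|,\qquad\partial|P|\leq(1+|a|)|P|+|W||c| .
\end{equation}
Put $h=|c|+d^{\ell-1}|P|$. Recall that $Q=1$ if $\ell=2$, and $Q=W$ if $\ell=1$. In both cases \eqref{eq.rad} gives
\[
\partial h\leq\big(1+|a|+d^{\ell-1}|W|\big)h\leq\Big(C_\eta'+\frac{(\alpha+2\beta)\eta}{d}\Big)h .
\]
For small $\eta$ we obtain $h\leq Cd^{-1/4}$. In particular $|c|\leq Cd^{-1/4}$.

We also have $|a|\leq Cd^{-1/4}$. This is clear if $\beta=0$. If $\beta=1$, it follows by integrating $a'=2b+2(E-P_1)/\alpha=O(d^{-5/4})$.

Since $W=P_1$, the second inequality in \eqref{eq.rad} gives $\partial|P|\leq(1+|a|+|c|)|P|$, and the coefficient is integrable along radii. Hence $P$ is bounded on $\Omega$, and then so are $c$ and $a$. These functions solve an autonomous polynomial system, so they extend holomorphically to a disc of fixed radius around each point of $\Omega$. The extensions agree on overlaps, because $\Omega$ is convex. Thus $\varphi=(E-P_1)/\alpha$ extends to a larger disc, contrary to the definition of $\Omega$.

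\smallskip
\emph{Step 2.} Put $\varrho_j=\frac12(\eta/|\varphi(x_j)|)^{1/\ell}\leq d(x_j)/2$. Let $t_j$ maximize
\[
(\varrho_j-|t-x_j|)^\ell\,|\varphi(t)|
\]
on the closed disc $|t-x_j|\leq\varrho_j$, and put $\varrho_j^*=\varrho_j-|t_j-x_j|$. Comparison with $t=x_j$ gives
\[
|\varphi(t_j)|\geq|\varphi(x_j)|,\qquad(\varrho_j^*)^\ell|\varphi(t_j)|\geq2^{-\ell}\eta .
\]
Maximality also gives $|\varphi|\leq2^\ell|\varphi(t_j)|$ on the disc $|t-t_j|\leq\varrho_j^*/2$.

Set $\delta_j=\frac14(\eta/|\varphi(t_j)|)^{1/\ell}$. Then $\delta_j\leq\varrho_j^*/2$ and $\delta_j\to0$. The functions \eqref{eq.resc} are bounded by $2^{-\ell}\eta$ on the unit disc, and $|\varphi_j(0)|=4^{-\ell}\eta$. Montel's theorem provides a subsequence with a non-zero limit.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARS} M.~J. Ablowitz, A.~Ramani and H.~Segur. A connection between nonlinear evolution equations and ordinary differential equations of P-type. I. \emph{J. Math. Phys.} 21 (1980), 715--721.

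\bibitem{BCLRS} J.-M. Barbaroux, H.~D. Cornean, L.~Le Treust, N.~Raymond and E.~Stockmeyer. Magnetic Dirac systems: Violation of bulk-edge correspondence in the zigzag limit. \emph{Lett. Math. Phys.} 114 (2024), 93.

\bibitem{Be} C.~Bennewitz. A proof of the local Borg--Marchenko theorem. \emph{Comm. Math. Phys.} 218 (2001), 131--132.

\bibitem{CFKS} H.~L. Cycon, R.~G. Froese, W.~Kirsch and B.~Simon. \emph{Schr\"odinger Operators}. Springer, 1987.

\bibitem{Da} L.~I. Danilov. On eigenvalues of the Landau Hamiltonian with a periodic electric potential. arXiv:2601.07495.

\bibitem{EKT} P.~Exner, T.~Kalvoda and M.~Tu\v{s}ek. A geometric Iwatsuka type effect in quantum layers. \emph{J. Math. Phys.} 59 (2018), 042105.

\bibitem{EK} P.~Exner and H.~Kova\v{r}\'{\i}k. Magnetic strip waveguides. \emph{J. Phys. A} 33 (2000), 3297--3311.

\bibitem{Ga} F.~R. Gantmacher. \emph{The Theory of Matrices}, Vol.~2. Chelsea, 1959.

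\bibitem{Iw} A.~Iwatsuka. Examples of absolutely continuous Schr\"odinger operators in magnetic fields. \emph{Publ. Res. Inst. Math. Sci.} 21 (1985), 385--401.

\bibitem{Kl} F.~Klopp. Absolute continuity of the spectrum of a Landau Hamiltonian perturbed by a generic periodic potential. \emph{Math. Ann.} 347 (2010), 675--687.

\bibitem{Ma} A.~Maichine. On the spectrum of the Iwatsuka Hamiltonian with equal asymptotic magnetic field limits. arXiv:2611.29799.

\bibitem{MP} M.~M\u{a}ntoiu and R.~Purice. Some propagation properties of the Iwatsuka model. \emph{Comm. Math. Phys.} 188 (1997), 691--708.

\bibitem{NV} S.~P. Novikov and A.~P. Veselov. Exactly solvable two-dimensional Schr\"odinger operators and Laplace transformations. \emph{Amer. Math. Soc. Transl. Ser. 2} 179 (1997), 109--132. arXiv:math-ph/0003008.

\bibitem{PQS} P.~Pol\'a\v{c}ik, P.~Quittner and Ph.~Souplet. Singularity and decay estimates in superlinear problems via Liouville-type theorems, I. \emph{Duke Math. J.} 139 (2007), 555--579.

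\bibitem{RS} M.~Reed and B.~Simon. \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}. Academic Press, 1978.

\bibitem{Th} L.~E. Thomas. Time dependent approach to scattering from impurities in a crystal. \emph{Comm. Math. Phys.} 33 (1973), 335--343.

\bibitem{Tu} M.~Tu\v{s}ek. On an extension of the Iwatsuka model. \emph{J. Phys. A} 49 (2016), 365205.

\bibitem{Za} L.~Zalcman. A heuristic principle in complex function theory. \emph{Amer. Math. Monthly} 82 (1975), 813--817.

\end{thebibliography}

\end{document}
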